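\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,a4wide}
\theoremstyle{definition}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{prop}[Thm]{Proposition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{Def}{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\Vol}{Vol}
\numberwithin{equation}{section}

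\begin{document}

\title{Fractional and intermediate growth in the components of\\ products of Dehn twists}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Uniform lower bounds for the slow volume growth in a symplectic mapping class come from the growth of Floer homology under iteration. On a surface this growth is bounded, linear or exponential. We show that in high dimensions it is almost arbitrary, already for products of Dehn twists on Brieskorn Milnor fibers. It can be comparable to $k^s$ for every large rational $s$ and for a dense set of large irrational $s$. Every large upper limit of a computable sequence occurs as the growth exponent, and no algorithm computes the exponent. The growth can also be strictly between polynomial and exponential.

The results on exponents follow from one theorem: up to a power of $k$, the counting function of any system of exponential Diophantine equations is the Floer growth of a product of Dehn twists.
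\end{abstract}

\section{Introduction}

The \emph{slow volume growth} of a compactly supported diffeomorphism $\phi$ is the polynomial rate at which the volumes of submanifolds increase under the iterates $\phi^k$. For symplectomorphisms it obeys uniform lower bounds. Polterovich \cite{Pol} found the first ones in the identity component. Frauenfelder and Schlenk \cite{FS} proved that the growth is at least linear throughout the component of a Dehn--Seidel twist. Kim, Kwon and Lee \cite{KKL} did the same for fibered twists on a large class of Liouville domains.

In the last two works the bound comes from the dimension of Lagrangian Floer homology, which depends only on the component of $\phi$. We therefore define the \emph{slow Floer growth} of the component by
$$
\sigma(\phi)=\sup_{L_0,L_1}\ \limsup_{k\to\infty}\frac{\log\big(1+\dim\HF(L_0,\phi^kL_1)\big)}{\log k}\in[0,\infty].
$$
Here $L_0,L_1$ run over closed exact Lagrangian branes, and the coefficients are complex.

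On a surface, the Nielsen--Thurston classification shows that these dimensions are bounded, linear or exponential in $k$. In higher dimensions the twists above give linear growth, and products of Penner type give exponential growth \cite{GWX,KK}. The comparison of such growth rates with the Nielsen--Thurston picture is pursued in \cite{GWX}, and for categories in \cite{DHKK,FFO}. A classification of that kind would suggest, at the least, that subexponential growth is polynomial and that its exponent is an integer.

In this paper we show that both statements fail. The examples live in the Brieskorn Milnor fibers
$$
W=\{z_0^{p_0}+\dots+z_n^{p_n}=1\}\subset\C^{n+1},\qquad p_i\ge2,
$$
which include the $A_k$-type fibers studied in \cite{KKL}.

\begin{Def}
A sequence $\beta(k)$, $k\ge1$, is a \emph{Floer growth sequence} if there is an integer $d$ with the following property. Every Brieskorn Milnor fiber with at least $d$ exponents $p_i\ge3$ carries a product $\phi$ of positive Dehn twists and a Lagrangian sphere $L$ such that
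\begin{itemize}
\item $\dim\HF(L,\phi^kL)=\beta(k)$ for all $k\ge1$, and
\item $\dim\HF(L_0,\phi^kL_1)=O(\beta(k))$ for all closed exact Lagrangian branes $L_0,L_1$.
\end{itemize}
\end{Def}

Thus $\beta$ is the growth of the whole component, and $\sigma(\phi)$ is the upper limit of $\log\beta(k)/\log k$. Moreover $\Vol(\psi^kL)\ge\mathrm{const}\cdot\beta(k)$ for every $\psi$ in the component of $\phi$, see \ref{F4} below. We write $\asymp$ for equality up to factors bounded away from $0$ and $\infty$.

\begin{theorem}\label{ThmA}
There is an integer $c_0$ such that the following holds.
\begin{enumerate}[label=(\arabic*)]
\item For all integers $c\ge c_0$ and $2\le u\le v$ there is a Floer growth sequence with
$$\beta(k)\asymp k^{\,c+\log u/\log v}.$$
\item Every real number $s\ge c_0$ that is the upper limit of a computable sequence of rational numbers equals $\sigma(\phi)$ for some product $\phi$ of Dehn twists on a Brieskorn Milnor fiber.
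\end{enumerate}
\end{theorem}

Part (1) covers all rational exponents greater than $c_0$ and a dense set of irrational ones. Part (2) covers every computable number $s\ge c_0$, and also some uncomputable ones.

\begin{theorem}\label{ThmB}
There is a Floer growth sequence with $\log\beta(k)=(1+o(1))\sqrt{k/2}\,\log k$.
\end{theorem}

In other words, there is a component with $\sigma(\phi)=\infty$ in which no pair of closed exact Lagrangian branes has exponentially growing Floer homology.

Theorem \ref{ThmA} comes from a general counting statement. By a \emph{system} we mean finitely many equations in finitely many variables $x_i\in\Z_{\ge0}$, each of one of the forms
$$
x_i=g(x_j)\quad(g\in\Z[t]),\qquad x_i=x_j+x_l,\qquad x_i=u^{x_j}\quad(u\in\Z,\ u\ge2).
$$
Let $\cN(k)$ be the number of solutions with all $x_i\le k$.

\begin{theorem}\label{ThmC}
For every system there is an integer $c_1$, depending only on the numbers of variables and equations, with the following property. For every integer $c\ge c_1$ there are a Floer growth sequence $\beta$ and a constant $C$ such that, for all large $k$,
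$$
C^{-1}k^c\,\cN(k/C)\ \le\ \beta(k)\ \le\ C\big(k^c\,\cN(k)+k^{c-2}\big).
$$
\end{theorem}

\begin{corollary}\label{CorD}
Suppose we are given a Brieskorn Milnor fiber, a word $\phi$ in the Dehn twists along its standard vanishing cycles, and an integer $c$. No algorithm decides whether $\sigma(\phi)<c$.
\end{corollary}

These theorems determine the Floer growth over $\C$, and hence give lower bounds for the volume growth. We do not claim that some representative of the component attains the bound. The dimensions and the constant $c_0$ are large, and we have not tried to reduce them.

The proofs have two parts. In Sections \ref{sec:floer} and \ref{sec:milnor} we show that the growth of the Serre functor of any directed algebra over $\Q$ gives a Floer growth sequence. This rests on Seidel's Picard--Lefschetz theory \cite{Sei}, from which the relation between monodromy and Serre functors comes, and on the computation of Futaki and Ueda \cite{FU}.

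In Section \ref{sec:div} we construct algebras whose Serre functor can be followed step by step. They are attached to families of divisors, and their growth is governed by chains of divisors with a common point. The construction is modeled on Van den Bergh's noncommutative blow-up \cite{VdB}, in which the Serre functor moves points along an orbit. Serre functors of glued algebras were used to compute entropy by Barbacovi and Kim \cite{BK}. The idea of encoding Diophantine equations in the growth of homology is due to Anick \cite{Ani}, who worked with Hilbert series and loop spaces. In Section \ref{sec:proofs} we choose the divisors and prove the theorems.

\section{Floer theory}\label{sec:floer}

\subsection{Properties of Floer homology}

Let $W$ be a Brieskorn Milnor fiber of dimension $2n\ge4$. We work in the category of twisted complexes over its Fukaya category of closed exact graded spin Lagrangians. Dimensions of graded vector spaces are total dimensions. We use the following known results.

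\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} For a framed Lagrangian sphere $S$ and a brane $Y$ we have $\tau_SY\cong\Cone(\hom(S,Y)\otimes S\to Y)$, see \cite[Corollary 17.17]{Sei}.
\item\label{F2} Composition and integration give a graded symmetric perfect pairing between $\HF^*(L_0,L_1)$ and $\HF^{n-*}(L_1,L_0)$, see \cite[Section 12]{Sei}.
\item\label{F3} Let $\mathfrak A_p$ be the category with objects $1,\dots,p$ whose morphisms, apart from the multiples of the identities, are $\hom(i,i+1)=\C[-1]$. The directed category of the standard distinguished basis of vanishing cycles in $W$ is $\mathfrak A_{p_0-1}\otimes\dots\otimes\mathfrak A_{p_n-1}$, see \cite[Theorem 1.1 and Section 3]{FU}.
\item\label{F4} Given $L_0$ and a metric, there is $c>0$ with $\Vol(L_1)\ge c\dim\HF(L_0,L_1)$ for all $L_1$. This is Crofton's inequality for a Lagrangian tomograph, see \cite[Section 5.2]{CGG}.
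\end{enumerate}

\subsection{Directed algebras}

A \emph{directed algebra} $A$ is a linear category with objects $1,\dots,m$ and finite-dimensional morphism spaces, such that $A(i,i)$ is the ground field and $A(i,j)=0$ for $i>j$. It has finite global dimension. The Serre functor on its bounded derived category of right modules is $\nu=-\otimes^{\mathbb L}_AA^*$. We write $\|Y\|$ for the dimension of the cohomology of $Y$, and set
$$a_k=a_k(A)=\|\nu^kA\|.$$
Every $Y$ is an iterated extension of $\|Y\|$ shifted simple modules, and each simple module has a finite projective resolution. Hence
\begin{equation}\label{eq:gen}
\|\nu^kY\|\le C\,\|Y\|\,a_k .
\end{equation}

We say that graded Lagrangian spheres $S_1,\dots,S_m$ \emph{represent} $A$ if the groups $\HF^*(S_i,S_j)$, $i<j$, lie in degree $0$ and, together with the units, form an algebra isomorphic to $A\otimes\C$. In this section we write $A$ for $A\otimes\C$.

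\begin{Lem}\label{lem:formal}
If $S_1,\dots,S_m$ represent $A$ and $n\ge3m$, then the full $A_\infty$-subcategory on these spheres is quasi-isomorphic to the trivial extension algebra $B=A\oplus A^*[-n]$.
\end{Lem}

Compare \cite{Sei2}, where trivial extensions are obtained by suspension.

\begin{proof}
By \ref{F2} the cohomology algebra is $B$. Take a strictly unital minimal model, and consider an operation $\mu^k$, $k\ge3$, on homogeneous inputs other than units. Suppose that $r$ inputs lie in $A^*[-n]$. At most $m-1$ consecutive inputs lie in the radical of $A$, so $k\le r+(r+1)(m-1)$.

The output has degree $rn+2-k$, which must be $0$ or $n$. This is impossible for $r=0$. For $r=1$ it forces $k=n+2$, and for $r\ge2$ it forces $k\ge(r-1)n+2$. Both contradict the bound on $k$.
\end{proof}

\subsection{Products of Dehn twists}

Let $A^+$ be the directed algebra obtained from $A$ by adding a last object $m+1$ such that the right $A$-module $A^+(-,m+1)$ is $A$.

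\begin{prop}\label{prop:growth}
Suppose that $S_1,\dots,S_m,L$ represent $A^+$ and that $n\ge3m+3$. Let $\phi=\tau_{S_1}\circ\dots\circ\tau_{S_m}$. Then for $k\ge1$ and all $L_0,L_1$,
$$
\dim\HF(L,\phi^kL)=a_1+\dots+a_k,\qquad \dim\HF(L_0,\phi^kL_1)=O(a_1+\dots+a_k).
$$
\end{prop}

\begin{proof}
Let $RY=\bigoplus_i\hom(S_i,Y)$, regarded as a right $A$-module. Let $\Psi E=E\otimes^{\mathbb L}_AS_\bullet$ be its left adjoint. Applying \ref{F1} $m$ times adds to $Y$ the terms
$$\hom(S_{i_r},Y)\otimes\hom(S_{i_{r-1}},S_{i_r})\otimes\dots\otimes\hom(S_{i_1},S_{i_2})\otimes S_{i_1}[r],\qquad i_1<\dots<i_r.$$
They form the reduced bar complex of $\Psi RY$, so there is an exact triangle
\begin{equation}\label{eq:tri}
\Psi RY\longrightarrow Y\longrightarrow\phi Y .
\end{equation}
By Lemma \ref{lem:formal}, $R\Psi E=E\oplus\nu E[-n]$. Applying $R$ to the first map in \eqref{eq:tri} gives the identity on the first summand. Therefore $R\phi Y\cong\nu RY[1-n]$.

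The complex $\hom(L_0,\Psi E)$ has cohomology of dimension at most $C\|E\|$. So \eqref{eq:gen} and \eqref{eq:tri} give
$$\dim\HF(L_0,\phi^{j+1}L_1)\le\dim\HF(L_0,\phi^jL_1)+Ca_j,$$
which proves the second claim.

For the first claim we compute in twisted complexes over $A^+\oplus(A^+)^*[-n]$. Give this algebra an additional \emph{weight}, equal to $0$ on $A^+$ and $1$ on its dual. The triangles \eqref{eq:tri} preserve the weight. We have $RL=A$ in weight $0$ and $\hom(L,S_\bullet)=A^*[-n]$ in weight $1$. Hence $\hom(L,\Psi R\phi^jL)$ is a shift of $\nu^{j+1}A$, and it lies in weight $j+1$.

For $j=0$ its map to $\HF(L,L)$ has rank one by \ref{F2}. Thus $\HF(L,\phi L)$ has dimension $a_1$ and weights at most $1$. Inductively $\HF(L,\phi^jL)$ has weights at most $j$. So for $j\ge1$ the map vanishes, and the dimension increases by exactly $a_{j+1}$.
\end{proof}

\section{Lagrangian spheres in Milnor fibers}\label{sec:milnor}

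\subsection{Posets}

For a finite poset $\Pi$, let $\cD(\Pi)$ be the bounded derived category of contravariant functors from $\Pi$ to finite-dimensional $\Q$-vector spaces. The projective $P_x$ has value $\Q$ at $y\le x$ and $0$ elsewhere. Listed in any linear extension of the order, the $P_x$ form a full exceptional collection.

\begin{Lem}\label{lem:cells}
For every $E\in\cD(\Pi)$ there are a finite simplicial complex $X$ and subcomplexes $X_y$, $y\in\Pi$, with $X_{y'}\subset X_y$ for $y\le y'$, such that $y\mapsto\widetilde C_*(X_y;\Q)$ is isomorphic to a shift of $E$.
\end{Lem}

\begin{proof}
After a shift, $E$ is a complex of sums of projectives in homological degrees $d,\dots,2d-2$ for some $d\ge2$. Start with a point, which belongs to every $X_y$. For each summand $P_x$ in degree $i$, in increasing order of $i$, we attach an $i$-cell to $X_x$. It belongs to those $X_y$ with $y\le x$.

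For $i=d$ the attaching map is constant. For $i>d$, the differential of the summand is a rational cellular cycle in the $(i-1)$-skeleton of $X_x$. This skeleton is $(d-1)$-connected, and $i-1\le2d-2$. By the rational Hurewicz theorem a nonzero multiple of the cycle is represented by a sphere. We attach the cell along this sphere and rescale the summand.

The reduced cellular chains of the $X_y$ then form the given complex. Using simplicial attaching maps and simplicial mapping cones makes $X$ simplicial.
\end{proof}

For $K\subset\Pi$ let $K^\perp\subset\cD(\Pi)$ be the subcategory of objects that are acyclic at all points of $K$. It is equivalent to the quotient of $\cD(\Pi)$ by the subcategory generated by the $P_\kappa$, $\kappa\in K$. Let $\overline P_x\in K^\perp$ correspond to $P_x$.

\begin{Lem}\label{lem:poset}
For every directed algebra $A$ over $\Q$ there are a finite poset $\Pi$, a subset $K$ whose complement is a chain $x_1<\dots<x_m$, and integers $d_i$, such that the graded endomorphism algebra of $\bigoplus_i\overline P_{x_i}[d_i]$ is $A$.
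\end{Lem}

\begin{proof}
We use induction on $m$, starting from the empty poset. Let $(\Pi',K')$ solve the problem for the subalgebra $A'$ on the first $m-1$ objects. Then $K'^\perp\simeq D^b(A')$. Let $E\in K'^\perp$ correspond to the module $A(-,m)$, and take $X$ from Lemma \ref{lem:cells}. Let $\Xi$ be the set of simplices of $X$, ordered by reverse inclusion.

Put $\Pi=\Pi'\sqcup\Xi\sqcup\{x_m\}$. For $y\in\Pi'$ and $\xi\in\Xi$ declare $y<\xi$ if $\xi\subset X_y$, and make $x_m$ the greatest element. This is a partial order. Put $K=K'\sqcup\Xi$, and consider
$$
T=\Cone\big(\operatorname{hocolim}_{\xi\in\Xi}P_\xi\to P_{x_m}\big).
$$
At $\xi\in\Xi$ it is acyclic, because the poset $\{\xi'\in\Xi\mid\xi'\ge\xi\}$ is contractible. At $y\in\Pi'$ it is the shifted reduced chain complex of the barycentric subdivision of $X_y$. So $T|_{\Pi'}$ is a shift of $E$. It follows that $T\in K^\perp$, and hence $T=\overline P_{x_m}$.

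The objects $\overline P_{x_i}$, $i<m$, are the previous ones extended by zero. Extension by zero is fully faithful and left adjoint to restriction. Thus the morphisms from them to $T$ form a shift of the module $A(-,m)$. Finally, $\Hom^*(T,Y)=H^*(Y(x_m))$ for $Y\in K^\perp$. So $T$ is exceptional and has no morphisms to the earlier objects.
\end{proof}

\subsection{Realization by vanishing cycles}

\begin{Thm}\label{thm:real}
For every directed algebra $A$ over $\Q$, the sequence $\beta(k)=a_1(A)+\dots+a_k(A)$ is a Floer growth sequence.
\end{Thm}

\begin{proof}
Apply Lemma \ref{lem:poset} to $A^+$, and suppose that $W$ has at least $3|\Pi|+1$ exponents $p_i\ge3$. After shifting objects, $\mathfrak A_2^{\otimes|\Pi|}$ is the incidence algebra of the lattice of subsets of $\Pi$. The map $x\mapsto\{y\mid y\le x\}$ embeds $\Pi$ in this lattice as a full subposet. So by \ref{F3} some of the standard vanishing cycles represent the incidence algebra of $\Pi$.

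Let $\Psi$ be the functor sending the $P_x$ to these spheres. By Lemma \ref{lem:formal},
$$
\Hom^*(\Psi E,\Psi F)=\Hom^*(E,F)\oplus\Hom^*(F,E)^*[-n].
$$
For an exceptional pair $(E,F)$ the second summand vanishes. Hence, if $\Psi E$ and $\Psi F$ are Lagrangian spheres, \ref{F1} shows that $\Psi$ sends the mutation $\Cone(\Hom^*(E,F)\otimes E\to F)$ to the sphere $\tau_{\Psi E}(\Psi F)$. Thus every exceptional collection obtained from $(P_x)$ by such mutations is sent to Lagrangian spheres, and $\Psi$ preserves the morphisms from earlier to later members.

Mutate so as to move all $P_\kappa$, $\kappa\in K$, to the right end of the collection. The remaining objects then lie in $K^\perp$, so they are the $\overline P_{x_i}$. After a change of gradings, the corresponding spheres represent $A^+$. Now apply Proposition \ref{prop:growth}.
\end{proof}

\section{Algebras attached to families of divisors}\label{sec:div}

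\subsection{Definition}

We call the elements of $\Z^2$ \emph{sites}, and write $e_1,e_2$ for the standard basis and $\delta=e_1+e_2$. The site $s=(m+b,b)$ has \emph{layer} $m$ and \emph{time} $b$. The construction starts from the following data, defined over $\Q$.
\begin{itemize}
\item A variety $Z$ of dimension $D$, which is $\PP^2$ or $(\PP^1)^D$.
\item A subgroup $\Gamma\subset\Z^2$ of finite index, acting on $Z$ through $GL_3(\Q)$ or $GL_2(\Q)^D$ respectively.
\item Divisors $i_s:\gamma_s\hookrightarrow Z$, $s\in\Z^2$, with $g\gamma_s=\gamma_{s+g}$ for $g\in\Gamma$. Each $\gamma_s$ is empty, or a line in $\PP^2$, or the graph of a morphism from the product of $D-1$ factors of $(\PP^1)^D$ to the remaining factor.
\end{itemize}

Let $T=\mathbb G_m^2$ act on a second plane $\PP^2$ with a fixed point $o$, at which the affine coordinates have weights $e_1,e_2$. Let $\cO_s$ be the skyscraper sheaf at $o$ of weight $s$. In the equivariant derived category,
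\begin{equation}\label{eq:ext}
\Hom^*(\cO_t,\cO_s)=
\begin{cases}\Q& t=s,\\ \Q[-1]& t=s-e_1\text{ or }s-e_2,\\ \Q[-2]& t=s-\delta,\\ 0&\text{otherwise,}\end{cases}
\end{equation}
and the Serre functor sends $\cO_s$ to $\cO_{s+\delta}[2]$. Put
$$
\cA=D^b_T(Z\times\PP^2),\qquad \cC=\bigoplus_sD^b(\gamma_s),\qquad M:\cC\to\cA,\quad M(U_s)=i_{s*}U_s\boxtimes\cO_s .
$$

Both categories have tilting families of line bundles. For $\cA$ take the products of the standard exceptional collections on $Z$ and on $\PP^2$, twisted by all characters of $T$. We choose these collections to contain the trivial bundles. On each $\gamma_s$ take the standard collection, twisted by a line bundle so positive that $\Hom^*(X,MU)$ lies in degree $0$ for all tilting objects $X\in\cA$ and $U\in\cC$. The bundles on $\gamma_s$ are restrictions of line bundles on $Z$, and we choose them $\Gamma$-equivariantly.

Let $\widetilde A$ be the linear category whose objects are all these tilting objects. Within each family the morphisms are the usual ones. In addition $\widetilde A(X,U)=\Hom(X,MU)$ and $\widetilde A(U,X)=0$. The group $\Gamma$ acts on $\widetilde A$ by moving $Z$ and translating the weights. The action is free on objects and has finitely many orbits, and
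$$A=\widetilde A/\Gamma$$
is a directed algebra over $\Q$.

The tensor powers of $A^*$ are $\Gamma$-graded, and their graded pieces are those of the tensor powers of $\widetilde A^*$. So $a_k(A)=\sum_P\|\nu^kP\|$, where $P$ runs over representatives of the $\Gamma$-orbits of indecomposable projective $\widetilde A$-modules. From now on we work with $\widetilde A$ and extend scalars to $\C$.

\subsection{The Serre functor}

An object of $D^b(\widetilde A)$ is a triple $(X,U,\mu)$ with $X\in\cA$, $U\in\cC$ and $\mu:MU\to X$. We omit $\mu$ when it is clear. The projectives are $(X,0)$ and $(MU,U,\mathrm{id})$ for tilting objects $X$ and $U$. Let $M^L$ and $M^R$ be the adjoints of $M$, so that $\nu_\cC M^L=M^R\nu_\cA$.

\begin{Lem}\label{lem:serre}
Let $X_1=\Cone(\mu)$. Then
$$
\nu(X,U,\mu)=(\nu_\cA X_1,U'),\qquad U'=\nu_\cC\Fib\big(M^LX_1\to U[1]\big).
$$
The arrow is adjoint to $X_1\to MU[1]$, and the structure map of $\nu(X,U,\mu)$ is adjoint to $U'\to M^R\nu_\cA X_1$.
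\end{Lem}

\begin{proof}
For $Y=(X,U,\mu)$ and a projective $P$ we have $\Hom^*(P,\nu Y)=\Hom^*(Y,P)^*$. Moreover,
$$\Hom^*(Y,(X_0,0))=\Hom^*(X_1,X_0),\qquad \Hom^*(Y,(0,U_0))=\Hom^*(U,U_0).$$
The first identity gives the first component. For the second component and the structure map, apply $\Hom^*(Y,-)^*$ to the triangle $(MU_0,0)\to(MU_0,U_0)\to(0,U_0)$. Its connecting map is dual to composition with $X_1\to MU[1]$.
\end{proof}

For $U\in D^b(\gamma_s)$ and $G\in D^b(Z)$ we define
$$
V_s(U)=(0,U),\qquad F_s(G)=(G\boxtimes\cO_s,\ i_s^!G).
$$
In both cases the second component sits at the site $s$, and the structure map of $F_s(G)$ is the counit. We also write $\omega=\omega_Z$ and
$$E_s(G)=V_{s+e_1}(i_{s+e_1}^!G[-1])\oplus V_{s+e_2}(i_{s+e_2}^!G[-1]).$$

\begin{Lem}\label{lem:step}
There are exact triangles
\begin{align*}
F_{s+\delta}(G')&\to\nu V_s(U)\to E_s(G')\oplus V_s(U\otimes\omega[D+1]), & G'&=i_{s*}U\otimes\omega[D+3],\\
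F_{s+\delta}(G')&\to\nu F_s(G)\to E_s(G'), & G'&=G(\gamma_s)\otimes\omega[D+2].
\end{align*}
\end{Lem}

\begin{proof}
In both cases $X_1=G_1\boxtimes\cO_s$. For $V_s(U)$ we have $G_1=i_{s*}U[1]$. For $F_s(G)$ we have $G_1=\Cone(i_{s*}i_s^!G\to G)=G(\gamma_s)$. Hence $\nu_\cA X_1=G'\boxtimes\cO_{s+\delta}$.

At a site $t\ne s$, Lemma \ref{lem:serre} gives $U'_t=i_t^!G'\otimes\Hom^*(\cO_t,\cO_{s+\delta})$. By \eqref{eq:ext} these components account for the subobject $F_{s+\delta}(G')$ and for $E_s(G')$.

At the site $s$ we must compute a fiber. In the first case it is
$$\Fib(i_s^*i_{s*}U[1]\to U[1])=U(-\gamma_s)[2].$$
Since $\omega_{\gamma_s}=\omega(\gamma_s)|_{\gamma_s}$, this gives $U'_s=U\otimes\omega[D+1]$. In the second case the map $i_s^*G(\gamma_s)\to i_s^!G[1]$ is an isomorphism, so $U'_s=0$.
\end{proof}

So an object $V_s$ stays at its site and emits an object $F$ at every step. An object $F$ travels along its layer. It creates new objects $V$ in the two neighboring layers, supported where it meets their divisors.

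\subsection{Paths}

A \emph{path} is a sequence of sites $s_0,\dots,s_r$ such that each difference $s_i-s_{i-1}$ has one of two forms, with $j_i\ge1$:
\begin{itemize}
\item an \emph{up-step} $j_i\delta-e_2$, which raises the layer by $1$ and the time by $j_i-1$;
\item a \emph{down-step} $j_i\delta-e_1$, which lowers the layer by $1$ and raises the time by $j_i$.
\end{itemize}
The sites of a path are distinct. Its \emph{duration} is $J=\sum j_i$. It \emph{passes through} $z\in Z$ if $z\in\gamma_{s_i}$ for all $i$, and it is \emph{realized} if it passes through some point. Let
$$\cK=\cO_{\gamma_{s_0}}\otimes^{\mathbb L}\dots\otimes^{\mathbb L}\cO_{\gamma_{s_r}}$$
be its Koszul complex.

A \emph{history} of length $k$ is a path together with integers $q_0,\dots,q_r,\ell\ge0$ such that $J+q_0+\dots+q_r+\ell=k$. Here $q_i$ is the number of steps spent waiting at $s_i$, and $\ell$ is the length of the final flight. A path has at most $\binom{k+r+1}{r+1}$ histories.

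We call a line bundle on $Z$ \emph{$k$-bounded} if its degrees are at most a fixed constant times $k+1$. Below, $\cL$ is such a bundle, and $V_s(\cL)$ means $V_s(\cL|_{\gamma_s})$.

\begin{Lem}\label{lem:upper}
The object $\nu^kV_{s_0}(\cL)$ is an iterated extension of pieces indexed by the histories of length $k$ of the realized paths starting at $s_0$. The piece of a history has type $V_{s_r}$ if $\ell=0$, and type $F_{s_r+\ell\delta}$ if $\ell\ge1$. Its norm is at most $C2^r(k+1)^D$. If $\gamma_{s_0}\cap\dots\cap\gamma_{s_r}$ is a reduced point, its norm is at most $C2^r$.
\end{Lem}

\begin{proof}
Iterate Lemma \ref{lem:step}, using $i_{t*}i_t^!G=G\otimes^{\mathbb L}\cO_{\gamma_t}(\gamma_t)[-1]$. As a complex on $Z$, the argument of each piece is a shift of $\cK$ tensored with $\cL$ and with $O(k)$ line bundles from a fixed finite set. It vanishes unless the path is realized.

The complex $\cK$ is built from $2^{r+1}$ line bundles, and $r\le k$. This gives the first bound. In the case of a reduced point, the cohomology of $\cK$ has length at most $2^{r+1}$, which gives the second.
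\end{proof}

The first component of $\nu^kV_{s_0}(\cL)$ is supported on $Z\times\{o\}$. Let $G_s\in D^b(Z)$ be the weight $s$ part of its direct image on $Z$. It is an iterated extension of the arguments of the pieces of type $F_s$, and
\begin{equation}\label{eq:norm}
\|\nu^kV_{s_0}(\cL)\|\ge\sum_s\dim H^*(Z,G_s).
\end{equation}
The next lemma rules out cancellation between these pieces.

\begin{Lem}\label{lem:lower}
Let $z\in Z$ lie on at most one divisor $\gamma_s$ in each layer. Let $s_0,\dots,s_r$ be the only path from $s_0$ to $s_r$ through $z$, and let $J$ be its duration. Suppose that $\ell\ge1$ and $q=k-J-\ell\ge0$. Then near $z$ the complex $G_{s_r+\ell\delta}$ is a direct sum of $\binom{q+r}{r}$ copies of a shift of $\cK$.
\end{Lem}

\begin{proof}
Only finitely many sites enter the first $k$ steps. Let $\Sigma$ be the set of those whose divisors contain $z$, and shrink $Z$ to a neighborhood of $z$ that misses the other divisors among them. Trivialize $\omega$ and $\cL$ there. Local equations of the $\gamma_s$ define a morphism $h$ to the affine space $\mathbb A^\Sigma$, with coordinates $t_s$, such that $\gamma_s=h^{-1}\{t_s=0\}$.

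After removing the factor $\omega[D]$, the formula in Lemma \ref{lem:serre} involves only direct and inverse images along Cartier divisors, their normal bundles, and operations on the factor $\PP^2$. So it makes sense over $\mathbb A^\Sigma$ with its coordinate hyperplanes, and it commutes with the derived pullback $h^*$. It therefore suffices to prove the claim over $\mathbb A^\Sigma$.

Over $\mathbb A^\Sigma$ all objects and triangles are $\Z^\Sigma$-graded. The pieces of $G_{s_r+\ell\delta}$ belong to the given path, and they are indexed by the $\binom{q+r}{r}$ solutions of $q_0+\dots+q_r=q$. Each piece is a shift of a twist of the module $Q=\cO/(t_{s_0},\dots,t_{s_r})$.

By Lemma \ref{lem:step} the shift depends only on the path, on $q$ and on $\ell$. No object $F$ meets a site of $\Sigma$ during its flight, since each layer contains at most one such site. So the twist is $\cO(\gamma_{s_1}+\dots+\gamma_{s_r})$ for every piece. Thus the pieces are copies of one graded module in one cohomological degree.

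The module $\mathrm{Ext}^1(Q,Q)$ is free over $Q$ on generators of degrees $-\deg t_{s_i}$. Its part of degree zero vanishes, so all the extensions split. Finally, $h^*Q=\cK$.
\end{proof}

It remains to treat the projectives coming from $\cA$.

\begin{Lem}\label{lem:ambient}
For a tilting object $X\in\cA$ there are a site $t$ and an exact triangle
$$(\nu_\cA^kX,0)\to\nu^k(X,0)\to Y_k,$$
where $Y_k$ is an iterated extension of shifts of the objects $\nu^{k-j}V_{t+j\delta}(\cL_j)$, $j=1,\dots,k$, with $k$-bounded $\cL_j$. Every site $t$ occurs for some $X$. Consequently
\begin{equation}\label{eq:ak}
a_k\le Ck^{D+2}+Ck\max\|\nu^jV_s(\cL)\|\qquad(k\ge1),
\end{equation}
where the maximum is over $j\le k$, all sites $s$ and all $k$-bounded $\cL$.
\end{Lem}

\begin{proof}
By Lemma \ref{lem:serre} there is a triangle $(\nu_\cA X,0)\to\nu(X,0)\to(0,M^R\nu_\cA X)$. An equivariant line bundle on $\PP^2$ receives morphisms from exactly one $\cO_t$, and they form a one-dimensional space. The Serre functor replaces $t$ by $t+\delta$, and twisting by a character translates $t$. Iterating the triangle gives the first two claims.

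We have $\|(\nu_\cA^kX,0)\|=O(k^{D+2})$. Every projective is a finite iterated extension of shifts of objects $(X,0)$ and $V_s(\cL)$. This gives \eqref{eq:ak}.
\end{proof}

\section{Proof of main theorems}\label{sec:proofs}

\subsection{Theorem \ref{ThmC}}

\paragraph{The divisors.}
We take $Z=(\PP^1)^D$ and an automorphism $f$ acting on each factor separately. There is one coordinate $x$ for each variable of the system, and $f$ fixes it. The other coordinates are called \emph{clocks}. On an \emph{additive clock} $f$ acts by $y\mapsto y+1$. On a \emph{multiplicative clock} of base $u$ it acts by $w\mapsto uw$.

We use four kinds of divisors, called \emph{marks}. Each is the closure of an affine hypersurface and is a graph, as required in Section \ref{sec:div}. The table gives the equation of each mark $\gamma$ and of its translate $f^b\gamma$.
$$
\begin{array}{c|cccc}
\text{mark}& y& w& [y+g(x)]& [wx]\\ \hline
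\gamma& y=0& w=1& y+g(x)=0& wx=1\\
f^b\gamma& y=b& w=u^b& y+g(x)=b& wx=u^b
\end{array}
$$
The translates of a clock mark $y$ or $w$ are pairwise disjoint. At a point where all additive clocks are finite and all multiplicative clocks lie in $\C^*$, at most one translate of any mark is present. We call its index $b$ the \emph{time of the mark} at that point.

We now write a word in the marks, called the \emph{core}. It begins with $y_0,y_0$. For each variable and each equation we append one block from the next table. In it, $y$ is the last mark written so far, and $y',y'',w$ are new clocks.
$$
\begin{array}{l|l}
\text{variable }x& y',\ [y+x],\ y'\\
x=g(x')& y',\ [y+x],\ y',\ [y+g(x')],\ y'\\
x=x'+x''& y',\ [y+x'],\ y',\ y'',\ [y'+x''],\ y'',\ [y+x],\ y''\\
x=u^{x'}& w,\ y,\ y',\ [y+x'],\ y',\ [wx],\ y'
\end{array}
$$
No two bracketed marks are adjacent, and every clock appears as a mark.

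Call a point \emph{good} if it lies on a translate of every mark of the core and the times are weakly increasing along the word. A mark placed between two copies of a clock must have the same time as that clock. So the first block says that $x=y'-y$ is a nonnegative integer, and each other block says that its equation holds.

Thus good points correspond bijectively to pairs consisting of a solution $\mathbf x$ and an integer value of $y_0$. The time spent in each block is the value of one of the variables. Hence the total time $\Theta(\mathbf x)$ spent in the core satisfies
\begin{equation}\label{eq:time}
\max_ix_i\le\Theta(\mathbf x)\le C\max_ix_i .
\end{equation}
At a good point, the clock marks and the marks $[y+x]$ of the variables cut out the reduced point.

Let $\kappa$ be the length of the core. We pad it with $\pi$ more copies of its first mark at the beginning and $\pi'$ more copies of its last mark at the end, where
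\begin{equation}\label{eq:pad}
\pi,\pi'\ge3\kappa+D+5 .
\end{equation}
Write the resulting word as $\gamma^0,\dots,\gamma^\lambda$, with $\lambda=\pi+\kappa+\pi'-1$. Any sufficiently large $\lambda$ can be obtained. The threshold depends only on the numbers of variables and equations.

For a site $s$ of time $b$ and layer $m$ modulo $\lambda+2$, put $\gamma_s=f^b\gamma^m$ if $0\le m\le\lambda$, and $\gamma_s=\emptyset$ if $m=\lambda+1$. Let $\Gamma$ be generated by $\delta$, acting by $f$, and by $(\lambda+2)e_1$, acting trivially. Let $A$ be the resulting algebra. Because of the empty layers, we may assume that a realized path stays in the layers $0,\dots,\lambda$.

\paragraph{The upper bound.}
Fix a starting site, and consider realized paths of duration at most $k$. Such a path visits each clock layer at most once. We say that it is \emph{crossing} if it visits both the first and the last layer of the core.

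A path that is not crossing meets at most one of the two paddings. It has at most $2\kappa+1$ sites in the core, since bracketed layers are not adjacent. So it has at most $\max(\pi,\pi')+2\kappa+1$ sites in all.

A step between two layers carrying the same clock cannot change the time, so it is the up-step with $j=1$. At most $2\kappa+2$ steps have an end in the core, and each has at most $2k$ possibilities. So there are $O(k^{2\kappa+2})$ paths that are not crossing. By Lemma \ref{lem:upper} and \eqref{eq:pad}, they contribute
$$O\big(k^{\max(\pi,\pi')+4\kappa+D+3}\big)=O(k^{\lambda-1})$$
to the norm of $\nu^kV_{s_0}(\cL)$.

Now let a crossing path pass through $z$. It visits every clock, so $z$ lies on at most one divisor in each layer. Hence the path visits each layer at most once, and its steps all go up or all go down. There is no down-step between the two initial marks $y_0,y_0$, so they all go up. Therefore $z$ is good.

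The starting site fixes the value of $y_0$. The path is then determined by the solution $\mathbf x$ and by its last layer. By \eqref{eq:time} there are $O(\cN(k))$ crossing paths. Each has $O(k^{\lambda+1})$ histories, and the corresponding pieces have bounded norm. Now \eqref{eq:ak} gives
\begin{equation}\label{eq:up}
a_k\le C\big(k^{\lambda+2}\cN(k)+k^\lambda\big).
\end{equation}

\paragraph{The lower bound.}
Let $s_0$ be in layer $0$, and consider $\nu^{k'}V_{s_0}(\cL)$ with $k/2\le k'\le k$. Only crossing paths lead from $s_0$ to layer $\lambda$. So the complexes $G_s$ in that layer have finite support.

Each solution with $\Theta(\mathbf x)+\lambda\le k/8$ gives a good point on $\gamma_{s_0}$. There is a unique path through this point from $s_0$ to layer $\lambda$, and its duration is $\Theta(\mathbf x)+\lambda$. Different solutions give different points. Lemma \ref{lem:lower} applies for every $1\le\ell\le k/8$, with $r=\lambda$ and $q\ge k/4$. By \eqref{eq:norm} and \eqref{eq:time}, for large $k$,
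$$
\|\nu^{k'}V_{s_0}(\cL)\|\ge C^{-1}k^{\lambda+1}\cN(k/C).
$$

In Lemma \ref{lem:ambient} choose $X$ with $t$ in layer $0$. The objects $\nu^{k-j}V_{t+j\delta}(\cL_j)$ are supported over the pairwise disjoint divisors $\gamma_{t+j\delta}$. So $Y_k$ is the direct sum of their shifts. Summing over $j\le k/2$ gives
$$a_k\ge C^{-1}k^{\lambda+2}\cN(k/C)-O(k^{D+2}).$$
Since $\lambda>D$, the error can be absorbed whenever $\cN(k/C)\ge1$. So for large $k$,
\begin{equation}\label{eq:low}
a_k\ge C^{-1}k^{\lambda+2}\cN(k/C).
\end{equation}

Summing \eqref{eq:up} and \eqref{eq:low} and applying Theorem \ref{thm:real} proves Theorem \ref{ThmC}, with $c=\lambda+3$. \qed

\subsection{Theorem \ref{ThmA} and Corollary \ref{CorD}}

For part (1) take the system
$$x_2=u^{x_1},\qquad x_3=v^{x_1},\qquad x_2=x_4+x_5.$$
For $x_1=i$ it has $u^i+1$ solutions, and their largest entry is $v^i$. Hence $\cN(k)\asymp k^{\log u/\log v}$. The numbers of variables and equations do not depend on $u$ and $v$. So part (1) follows from Theorem \ref{ThmC}.

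For part (2) we use Matiyasevich's theorem on singlefold representations, see \cite{Mat,JM}. It says that every recursively enumerable set is the set of parameter values for which some equation, built from nonnegative integers and variables by addition, multiplication and $t\mapsto2^t$, has a solution in nonnegative integers. Moreover, the equation can be chosen so that the solution is unique when it exists.

Such an equation can be rewritten as a system without changing the number of solutions. One introduces a variable for every subterm, and expresses products by $(x+x')^2=x^2+x'^2+2xx'$. We apply this once, to the set of quadruples $(e,i,u,v)$ such that the Turing machine with number $e$ returns $(u,v)$ on the input $i$.

Write $s=c+\theta$ with $c\in\Z$ and $0\le\theta<1$. Then $\theta=\limsup u_i/v_i$ for a computable sequence of pairs of integers with $0\le u_i\le v_i$ and $v_i\ge1$. Add an equation that sets $e$ equal to the number of a machine computing this sequence. The resulting system has exactly one solution for each $i$. Let $\tau$ be one more than the sum of all its variables, and add
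$$
x=2^{u\tau},\qquad x'=2^{v\tau},\qquad x=x''+x''' .
$$
The numbers of variables and equations are independent of $s$.

For each $i$ there are now $2^{u_i\tau_i}+1$ solutions. The auxiliary variables are $O(\tau_i^2)$, so the largest entry of each solution is comparable to $2^{v_i\tau_i}$. Since $\tau_i>i$, only $O(\log k)$ values of $i$ contribute to $\cN(k)$. It follows that
$$\limsup_{k\to\infty}\frac{\log\cN(k)}{\log k}=\theta.$$
If $s$ exceeds a universal constant, Theorem \ref{ThmC} gives $\sigma(\phi)=c+\theta=s$. This proves Theorem \ref{ThmA}. \qed

\begin{proof}[Proof of Corollary \ref{CorD}]
In Theorem \ref{ThmC} we have $\sigma(\phi)\ge c$ if the system has a solution, and $\sigma(\phi)\le c-2$ otherwise. Solvability is undecidable, by the negative solution of Hilbert's tenth problem \cite{Mat}. So it suffices to produce the word $\phi$ effectively.

The integer $c$ and the algebra $A^+$ are explicit. A poset, a sequence of mutations and an isomorphism as in the proof of Theorem \ref{thm:real} exist. Each candidate can be checked by linear algebra over $\Q$, so a search finds them. Each sphere $S_i$ is then given as the image of a standard vanishing cycle under a word in the standard twists. Thus $\tau_{S_i}$ is an explicit conjugate of a standard twist.
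\end{proof}

\begin{Rem}
For every directed algebra over $\Q$ the sequence $a_k$ is computable. So the computability hypothesis in Theorem \ref{ThmA}(2) is necessary for the classes given by Theorem \ref{thm:real}. The estimates \eqref{eq:up} and \eqref{eq:low} also show that, in the examples of Theorem \ref{ThmA}, the Serre functor of $A$ has categorical polynomial entropy $\sigma(\phi)-1$ in the sense of \cite{FFO}.
\end{Rem}

\subsection{Theorem \ref{ThmB}}

Let $Z=\PP^2$, with affine coordinates $(x,y)$, and let $\Gamma=\Z^2$. The generators $e_1$ and $\delta$ act by the commuting maps
$$(x,y)\mapsto(x+1,y+x),\qquad (x,y)\mapsto(x,y+1).$$
Let $\gamma_0=\{y=0\}$. The site of layer $m$ and time $b$ then carries the line
$$
y=mx-\tfrac12m(m+1)+b .
$$

Lines in adjacent layers have different slopes. So a realized path with $r\ge1$ passes through a single point $z=(x,y)$, which is affine and is determined by the first step. In layer $m$, the only line that can contain $z$ has time
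$$b(m)=y-mx+\tfrac12m(m+1).$$

Put $\rho=m+1-x$. Then $b(m+1)-b(m)=\rho$ and $b(m-1)-b(m)=1-\rho$. So an up-step from layer $m$ requires an integer $\rho\ge0$, and a down-step requires an integer $\rho\le0$. In both cases the step has $j=|\rho|+1$, and it increases $|\rho|$ by one.

Hence a realized path never changes direction. It is determined by its first step and by $r$, and its duration is at least $r(r+1)/2$. From a given site there are $O(k^2)$ realized paths of duration at most $k$, and they all have $r\le\sqrt{2k}$. Lemma \ref{lem:upper} and \eqref{eq:ak} give
$$
\log a_k\le\max_{r\le\sqrt{2k}}\log\binom{k+r+1}{r+1}+O(\sqrt k)=\sqrt{k/2}\,\log k+O(\sqrt k).
$$

For the lower bound take $s_0=0$ and $z=(1,0)$, so that $\rho=0$ at $s_0$. For every $r$ there is a path of $r$ up-steps through $z$, of duration $r(r+1)/2$. It is the only path through $z$ with these ends. The complexes $G_s$ in layers $m\ge1$ have finite support.

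Fix $0<\epsilon<1$, and take $r=\lfloor(1-\epsilon)\sqrt{2k}\rfloor$ and $\ell=1$. For large $k$ we have $q\ge\epsilon k/2$ in Lemma \ref{lem:lower}. Since $V_0(\cO)$ has a finite projective resolution, that lemma and \eqref{eq:norm} give
$$
Ca_k\ge\|\nu^kV_0(\cO)\|\ge\binom{q+r}{r}\ge\Big(\frac{\epsilon k}{2r}\Big)^r .
$$
Thus $\log a_k\ge(1-\epsilon)\sqrt{k/2}\,\log k-O(\sqrt k)$.

As $\epsilon$ is arbitrary, $\log a_k=(1+o(1))\sqrt{k/2}\,\log k$. The same asymptotics hold for $\log(a_1+\dots+a_k)$, and Theorem \ref{thm:real} completes the proof. \qed

\end{document}
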